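\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\polylog}{\mathrm{polylog}}

\begin{document}

\title{Linear-Size Hopsets with Polylogarithmic Hopbound,\\ and a Nearly Matching Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an undirected weighted graph on $n$ vertices, and fix $\eps>0$. We study the smallest $\beta$ for which $G$ must have a $(1+\eps,\beta)$-hopset with $O(n^{1+1/\kappa})$ edges, and the analogous question for near-additive emulators and spanners. The best known bound, $\beta=O(\log\kappa/\eps)^{\log\kappa}$, goes back to the spanners of Elkin and Peleg from 2001. Elkin and Neiman asked whether $\beta$ can be polynomial in $\kappa$.

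We show that it can: $\beta=\kappa^{\log(1/\eps)+O(1)}$ suffices. In particular, for every constant $\eps>0$, every graph has a $(1+\eps)$-hopset with $O(n)$ edges and polylogarithmic hopbound. Every unweighted graph has a $(1+\eps,\polylog\, n)$-emulator with $O(n)$ edges, and such a spanner with $O(n\log\log n)$ edges. The hopset and the emulator can be built in almost-linear time.

We also show that the degree of the polynomial is asymptotically optimal. For fixed small $\eps$ and large $\kappa$, all three objects require $\beta\ge\kappa^{\log(1/\eps)-\log\log(1/\eps)-O(1)}$, where the previous lower bound was $\Omega(\kappa)$. Thus the optimal hopbound at linear or near-linear size is $(\log n)^{(1\pm o(1))\log(1/\eps)}$, with the $o(1)$ term vanishing as $\eps\to0$.
\end{abstract}

\section{Introduction}

This paper is about the sparse structures used to compute $(1+\eps)$-approximate shortest paths in an undirected graph $G=(V,E,w)$ with $n$ vertices. Let $H$ be a set of weighted edges on $V$, none of them lighter than the distance between its endpoints. We call $H$ a {\em $(1+\eps,\beta)$-hopset} if every $u,v\in V$ are joined in $G\cup H$ by a path with at most $\beta$ edges and length at most $(1+\eps)d_G(u,v)$. For unweighted $G$, we call $H$ a {\em $(1+\eps,\beta)$-emulator} if $d_H(u,v)\le(1+\eps)d_G(u,v)+\beta$ for all $u,v$. An emulator that is a subgraph of $G$ is a {\em spanner}.

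The parameter $\beta$ governs the algorithms that use these objects. For example, the multi-source algorithms of Elkin and Neiman \cite{EN20b}, in the centralized, parallel and distributed models, build a hopset and then perform one rectangular distance product per hop. The basic question is how small $\beta$ can be when $H$ has $O(n^{1+1/\kappa})$ edges.

Below we describe earlier work and our results, first for hopsets, then for emulators and spanners, and then for lower bounds. All logarithms are in base 2.

\subsection{Hopsets}

Hopsets were introduced by Cohen \cite{C00}, who obtained size $\tilde O(n^{1+1/\kappa})$ and hopbound $(\log n/\eps)^{O(\log\kappa)}$. Elkin and Neiman \cite{EN19a} reduced the hopbound to
\begin{equation}\label{eq:old}
\beta=O\left(\frac{\log\kappa}{\eps}\right)^{\log\kappa}.
\end{equation}
Huang and Pettie \cite{HP19}, and independently Elkin and Neiman \cite{EN19b}, showed that the emulator of Thorup and Zwick \cite{TZ06} is also a hopset. With a parameter $k$, it has size $O(n^{1+1/(2^{k+1}-1)})$ and hopbound $O(k/\eps)^k$ \cite{HP19}.

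For constant $\eps$, the bound \eqref{eq:old} is $\kappa^{\Theta(\log\log\kappa)}$. At near-linear size it is $(\log n)^{\Theta(\log\log\log n)}$. A polynomial dependence on $\kappa$ was known only for stretch larger than 3 \cite{EGN19,BP20}. In their survey \cite{EN20a}, Elkin and Neiman ask whether it can be achieved with stretch $1+\eps$, for hopsets or for spanners.

We answer both questions affirmatively. Theorem~\ref{thm:hopset} shows that the Thorup--Zwick hopset has hopbound $O(1/\eps)^k$, with an absolute constant in the base, for all $\eps$ simultaneously. Hence size $O(n^{1+1/\kappa})$ is possible with
\[
\beta=\kappa^{\log(1/\eps)+O(1)}~.
\]
With $\kappa=\log n$ this gives, for every constant $\eps$, hopsets of linear size and polylogarithmic hopbound. Table~\ref{table} compares the bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
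\hline
Size & Bound on $\beta$ & Previous & This paper\\
\hline
$O(n^{1+1/\kappa})$ & upper & $\kappa^{\log\log\kappa+\log(1/\eps)+O(1)}$ & $\kappa^{\log(1/\eps)+O(1)}$\\
\hline
$n^{1+1/\kappa}$ & lower & $\Omega(\kappa)$ & $\kappa^{\log(1/\eps)-\log\log(1/\eps)-O(1)}$\\
\hline
$O(n)$ & upper & $(\log n)^{\log\log\log n+\log(1/\eps)+O(1)}$ & $(\log n)^{\log(1/\eps)+O(1)}$\\
\hline
$n\cdot\polylog\, n$ & lower & $(\log n)^{1-o(1)}$ & $(\log n)^{\log(1/\eps)-\log\log(1/\eps)-O(1)}$\\
\hline
\end{tabular}
\caption{$(1+\eps,\beta)$-hopsets and emulators, for a fixed small $\eps$ and large $\kappa\le\log n$. The $O(1)$ terms are absolute constants.}\label{table}
\end{table}

\subsection{Emulators and Spanners}

The bound \eqref{eq:old} first appeared in the spanners of Elkin and Peleg \cite{EP04}, which have $O_{\eps,\kappa}(n^{1+1/\kappa})$ edges. Later constructions \cite{TZ06,P09,ABP18,HP19} improved the size, or handled all $\eps$ at once, but kept the factor $(\log\kappa)^{\Theta(\log\kappa)}$. Smaller additive terms are known for larger stretch \cite{P09,EGN19,BP20,NS22,CL26}. Reductions between these objects and hopsets are given in \cite{KP22,AFG26}.

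We obtain $\beta=\kappa^{\log(1/\eps)+O(1)}$ for emulators with $O(n^{1+1/\kappa})$ edges, and for spanners with $O_{\eps,\kappa}(n^{1+1/\kappa})$ edges (Theorems~\ref{thm:emu} and~\ref{thm:span}). For constant $\eps$, a polylogarithmic additive term needs only $O(n)$ edges in an emulator, and $O(n\log\log n)$ edges in a spanner. These last two results extend to weighted graphs. There, as in \cite{EGN19}, the additive term is multiplied by the largest edge weight on the shortest path.

\subsection{Lower Bounds}

Abboud, Bodwin and Pettie \cite{ABP18} proved lower bounds of the form $\beta=\Omega(1/(\eps\log\kappa))^{\log\kappa-O(1)}$. These determine the behavior of $\beta$ when $\kappa$ is fixed and $\eps\to0$, but they are vacuous once $\eps\ge1/\log\kappa$. For fixed $\eps$, the only bound we are aware of is $\beta=\Omega(\kappa)$, which comes from graphs of large girth (see \cite{NS22}).

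Theorem~\ref{thm:lower} shows that for fixed small $\eps$, all three objects need
\[
\beta\ge\kappa^{\log(1/\eps)-\log\log(1/\eps)-O(1)}~.
\]
This holds in unweighted graphs, for all large $\kappa$ up to $\log n$. So $\beta$ is a polynomial in $\kappa$ of degree $(1\pm o(1))\log(1/\eps)$. We leave open the additive gap of $\log\log(1/\eps)+O(1)$ in the degree.

\subsection{Additional Results}

A {\em pairwise $(1+\eps)$-spanner} for a set $\cP$ of vertex pairs is a subgraph that preserves their distances up to a factor $1+\eps$. In weighted graphs, the constructions of \cite{KP22,ES23} exceed $n+|\cP|$ by a super-polylogarithmic factor in the worst case. For constant $\eps$, we show that $O(n\log\log n)+|\cP|\cdot\polylog\, n$ edges suffice.

Our linear-size hopsets and emulators with polylogarithmic $\beta$ can be built in $|E|\cdot n^{o(1)}$ time. This yields near-additive distances from a set $S$ of sources in time $|E|\cdot n^{o(1)}+O(|S|n\log n)$, with polylogarithmic $\beta$. In PRAM, the hopsets can be built in polylogarithmic time and $\tilde O(|E|\cdot n^\rho)$ work, for any constant $\rho>0$.

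\subsection{Technical Overview}

The Thorup--Zwick construction has $k+1$ levels of sampled vertices. A {\em jump} between two vertices of a shortest path climbs from both of them to level $i$, and joins the two vertices reached by one edge. Its error is proportional to the lengths of the climbs. The analyses of \cite{EP04,TZ06,HP19,EN19b} fix a distance threshold for each level. In each segment of the path they jump from the first to the last vertex whose climb is below the threshold, and recurse on the rest. The jump may cover very little of the segment, so its error is charged to the whole segment. A point of the path can then be charged on every level, which forces one to replace $\eps$ by $\eps/k$.

We take the longest jump whose error is, up to a small additive term, at most $\eps$ times {\em its own} length. Different jumps cover disjoint parts of the path, so the stretch does not accumulate. The difficulty is that the uncovered vertices may now have very short climbs, and near them the recursion must use very short segments. However, since the jump is longest, the length of a climb grows at least linearly with the distance from the jump. Consequently there are few short segments. We show that the sum of the square roots of the segment scales grows by a factor of only $O(1/\sqrt\eps)$ per level, and this bounds the number of hops.

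For the lower bound we iterate the obstacle product of \cite{AB17,ABP18}. It places copies of an inner graph in a row, and links them by long connecting paths that make it expensive to walk backwards. Each iteration dilutes the hard part of the graph by these connectors, and this is what restricts \cite{ABP18} to $\eps<1/\log\kappa$. We undo the dilution by taking a direct product of randomly {\em shifted} copies of the graph, so that every layer is hard in some coordinate. (Products of layered graphs, without shifts, were used in \cite{H03,AB17}.) To lose nothing in the product, we prove a local form of uniqueness of shortest paths. A walk can leave its designated path only near places where it often steps backwards, and these places are the same in all coordinates.

\subsection{Organization}

Section~\ref{sec:prel} recalls the Thorup--Zwick construction. Section~\ref{sec:hop} bounds its hopbound, and Section~\ref{sec:emu} treats emulators and spanners. The lower bound is in Section~\ref{sec:lower}, which can be read independently. Appendix~\ref{sec:alg} contains the centralized and PRAM constructions. We make no attempt to optimize constants.

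\section{Preliminaries}\label{sec:prel}

\paragraph{Shortest Paths.} For the upper bounds we may assume that $G$ is connected and has positive weights. We write $d=d_G$. Fix a shortest path $P_{uv}$ for every pair, breaking ties consistently, so that two such paths that meet intersect in a common subpath. Let $W(u,v)$ be the largest edge weight on $P_{uv}$.

\paragraph{The Thorup--Zwick Construction.} Fix an integer $k\ge1$ and probabilities $q_0,\dots,q_{k-1}$. Let $A_0=V$. For $i<k$, form $A_{i+1}$ by keeping each vertex of $A_i$ independently with probability $q_i$. Set $A_{k+1}=\emptyset$ and $n_i=\mathbb{E}|A_i|$.

The {\em pivot} $p_{i+1}(u)$ of $u\in A_i$ is a nearest vertex of $A_{i+1}$, and $\delta_i(u)=d(u,p_{i+1}(u))$. If $A_{i+1}$ is empty, there is no pivot and $\delta_i(u)=\infty$. The {\em bunch} and the {\em half-bunch} of $u$ are
\[
B_i(u)=\{v\in A_i: d(u,v)<\delta_i(u)\},\qquad B'_i(u)=\{v\in A_i: d(u,v)<\delta_i(u)/2\}~.
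\]
For every $0\le i\le k$ and $u\in A_i$, the set $H$ contains edges from $u$ to $p_{i+1}(u)$ and to all of $B'_i(u)$, weighted by distance. Loops are discarded. The hopset of \cite{HP19} uses full bunches, so it contains $H$, and our stretch and hop bounds apply to it as well.

Let $i<k$, condition on $A_i$, and list its vertices by distance from $u$. All members of $B_i(u)$ precede the first member of $A_{i+1}$. So $|B_i(u)|$ is dominated by a geometric random variable, and
\begin{equation}\label{eq:bunch}
\mathbb{E}|B_i(u)|\le1/q_i,\qquad \mathbb{E}|B_i(u)|^3\le6/q_i^3~.
\end{equation}
Since $\mathbb{E}|A_k|^2\le n_k^2+n_k$, we get
\begin{equation}\label{eq:size}
\mathbb{E}|H|=O\Big(n+n_k^2+\sum_{i<k}n_i/q_i\Big)~.
\end{equation}

\begin{lemma}[\cite{HP19}]\label{lem:size}
Let $\nu=n^{1/(2^{k+1}-1)}$ and $q_i=\frac12(2\nu)^{-2^i}$. Then $\mathbb{E}|H|=O(n\nu)$.
\end{lemma}
\begin{proof}
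We have $n_i=n2^{-i}(2\nu)^{1-2^i}$. Thus $n_i/q_i=4n\nu2^{-i}$ and $n_k^2\le n\nu$.
\end{proof}

\paragraph{Jumps.} For $x\in V$ let $c_0(x)=x$ and $r_0(x)=0$. If $A_{i+1}\ne\emptyset$, let
\[
c_{i+1}(x)=p_{i+1}(c_i(x)),\qquad r_{i+1}(x)=r_i(x)+\delta_i(c_i(x))~,
\]
and otherwise let $r_{i+1}(x)=\infty$. When $r_i(x)$ is finite, $H$ contains a walk from $x$ to $c_i(x)\in A_i$ with length $r_i(x)$ and at most $i$ edges. The stretch analysis uses only the following standard property of $H$. It holds for any choice of pivots in $A_{i+1}$, nearest or not.

\begin{claim}\label{cl:jump}
Let $x,y\in V$, $0\le i\le k$ and $\Delta_i=r_i(x)+d(x,y)+r_i(y)$. If $3\Delta_i<r_{i+1}(x)$, then $H$ contains an $x$--$y$ walk with at most $2i+1$ edges and length at most $d(x,y)+2r_i(x)+2r_i(y)$.
\end{claim}
\begin{proof}
The hypothesis implies that $\Delta_i$ is finite, and that
\[
\delta_i(c_i(x))=r_{i+1}(x)-r_i(x)>2\Delta_i\ge2d(c_i(x),c_i(y))~.
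\]
So $c_i(y)\in B'_i(c_i(x))$. Climb from $x$ to $c_i(x)$, cross to $c_i(y)$, and descend to $y$.
\end{proof}

\section{Hopsets with Polynomial Hopbound}\label{sec:hop}

\subsection{Bounding the Error Along a Path}\label{sec:path}

We state the main argument abstractly, so that it also applies to emulators. Let $P$ be a shortest path, and write $s\preceq t$ if the vertex $s$ appears on it no later than $t$. A {\em segment} $J=[s,t]$ is a subpath, possibly a single vertex, and its length is $|J|=d(s,t)$.

Suppose that each segment has an {\em error} $F(J)=F(s,t)\ge0$. Suppose also that for some $h\ge2$ we have functions $f_1,\dots,f_h$ from the vertices of $P$ to $[0,\infty]$, with $f_h\equiv\infty$. For a real $R>0$, call a segment $J$ {\em $(i,R)$-clear} if
\[
|J|\le R/8\qquad\text{and}\qquad f_i(x)\ge R\ \text{ for every vertex $x$ of $J$.}
\]
We assume three properties.
\begin{itemize}
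\item[(F1)] $F(s,s)=0$, $F(s,t)\le1$ for consecutive vertices, and $F(s,t)\le F(s,x)+F(x,t)$ for $s\preceq x\preceq t$.
\item[(F2)] If $J$ is $(1,R)$-clear for some $R\ge32$, then $F(J)\le1$.
\item[(F3)] If $1\le i<h$, $s\preceq t$ and $3(f_i(s)+d(s,t)+f_i(t))<f_{i+1}(s)$, then
\[
F(s,t)\le2f_i(s)+2f_i(t)+2i+1~.
\]
\end{itemize}
Fix $0<\eps\le1$. The next lemma splits a clear segment into one jump and several segments that are clear one level lower.

\begin{lemma}\label{lem:split}
Let $1\le i<h$, let $J$ be $(i+1,R)$-clear, and let $1\le T\le R/32$. The vertices of $J$ can be partitioned into segments $I,J_1,\dots,J_m$ such that, for some numbers $R_1,\dots,R_m\ge T$:
\begin{itemize}
\item[(a)] $F(I)\le\eps|I|+4T+2i+1$;
\item[(b)] each $J_j$ is $(i,R_j)$-clear;
\item[(c)] $m\le2R/T+2$ and $\sum_j\sqrt{R_j}\le34\sqrt{R/\eps}$.
\end{itemize}
\end{lemma}
\begin{proof}
We first find a segment $I=[s,t]$ that satisfies (a) and
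\begin{equation}\label{eq:grow}
f_i(x)\ge T+\tfrac{\eps}{4}\,d(x,I)\qquad\text{for every vertex $x$ of $J$ outside $I$.}
\end{equation}
Let $g(x)=\max\{0,f_i(x)-T\}$. Call a segment $[s,t]$ of $J$ {\em admissible} if $2g(s)+2g(t)\le\eps\, d(s,t)$.

If there is an admissible segment, let $I=[s,t]$ be a longest one. Then $f_i(s)+f_i(t)\le2T+\eps|I|/2$, so
\[
f_i(s)+|I|+f_i(t)\le R/16+3R/16=R/4~.
\]
Since $f_{i+1}(s)\ge R$, property (F3) applies and gives (a). If $x$ precedes $s$ in $J$, then $[x,t]$ is not admissible. Hence
\[
2g(x)>\eps\, d(x,s)+\eps\, d(s,t)-2g(t)\ge\eps\, d(x,s)~.
\]
In particular $g(x)>0$, so $f_i(x)=T+g(x)$ and \eqref{eq:grow} follows. Vertices after $t$ are symmetric.

If no segment is admissible, let $I$ consist of one vertex $s=t$ that minimizes $g$ on $J$. Then $F(I)=0$. Every other vertex $x$ has $4g(x)\ge2g(x)+2g(s)>\eps\, d(x,s)$, which again gives \eqref{eq:grow}.

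Next we partition the vertices after $t$. Define
\[
a_0=0,\qquad R_j=T+\eps a_j/4,\qquad a_{j+1}=a_j+R_j/8~,
\]
and let $N$ be the largest index with $a_N<R/8$. For $0\le j\le N$, the $j$-th piece consists of the vertices $x$ of $J$ after $t$ with $a_j<d(t,x)\le a_{j+1}$. These pieces cover all vertices of $J$ after $t$. We discard the empty ones, and by \eqref{eq:grow} the $j$-th piece is otherwise $(i,R_j)$-clear. Since $a_N\ge NT/8$, there are at most $R/T+1$ pieces.

For $a\in[a_j,a_{j+1}]$ we have $\eps a/4\le R_{j+1}=(1+\eps/32)R_j\le2R_j$, and so $R_j\ge\eps a/8$. Therefore
\[
\sum_{j<N}\sqrt{R_j}=\sum_{j<N}\frac{8(a_{j+1}-a_j)}{\sqrt{R_j}}\le8\int_0^{R/8}\sqrt{\frac{8}{\eps a}}\,da=16\sqrt{R/\eps}~.
\]
The last piece adds $\sqrt{R_N}\le\sqrt R$. Partitioning the vertices before $s$ in the same way proves (b) and (c).
\end{proof}

The $m+1$ segments of this partition are separated by $m$ single edges. So (F1) gives
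\begin{equation}\label{eq:rec}
F(J)\le\eps|I|+4T+2i+1+\sum_{j=1}^m\big(F(J_j)+1\big)~.
\end{equation}
We now solve this recursion. The point is that the coefficient of $|J|$ is the same on all levels.

\begin{lemma}\label{lem:main}
Let $2\le i\le h$ and $\gamma_i=40^{i-1}\eps^{1-i/2}$. If $R\ge32^i$ and $J$ is $(i,R)$-clear, then
\[
F(J)\le\eps|J|+\gamma_i\sqrt R~.
\]
\end{lemma}
\begin{proof}
For a $(2,R)$-clear segment, use Lemma~\ref{lem:split} with $T=\sqrt R$, which lies between $32$ and $R/32$. By (F2), every $J_j$ has error at most 1. Since $m\le2\sqrt R+2$, inequality \eqref{eq:rec} gives
\[
F(J)\le\eps|J|+8\sqrt R+7\le\eps|J|+\gamma_2\sqrt R~.
\]

Now assume the statement for some $2\le i<h$. Let $J$ be $(i+1,R)$-clear with $R\ge32^{i+1}$, and use Lemma~\ref{lem:split} with $T=32^i$. As $R\ge32T$ and $\sqrt T\le40^{i-1}\le\gamma_i$, we have
\[
4T+2i+1\le5T\le\sqrt{TR}\le\gamma_i\sqrt R~.
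\]
Each $R_j$ is at least $32^i$, so by induction $F(J_j)+1\le\eps|J_j|+(\gamma_i+1)\sqrt{R_j}$. Also $|I|+\sum_j|J_j|\le|J|$. Substituting in \eqref{eq:rec},
\[
F(J)\le\eps|J|+\gamma_i\sqrt R+34(\gamma_i+1)\sqrt{R/\eps}\le\eps|J|+40\gamma_i\sqrt{R/\eps}=\eps|J|+\gamma_{i+1}\sqrt R~.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:path}
$F(P)\le2\eps|P|+3(1600/\eps)^{h-1}$.
\end{lemma}
\begin{proof}
Since $f_h\equiv\infty$, the path $P$ is $(h,R)$-clear for $R=8|P|+32^h$. By the AM--GM inequality,
\[
\gamma_h\sqrt R\le\eps R/8+2\gamma_h^2/\eps\le\eps|P|+4\cdot32^{h-1}+2(1600/\eps)^{h-1}~.
\]
Now apply Lemma~\ref{lem:main}, and note that $4\cdot32^{h-1}\le1600^{h-1}$.
\end{proof}

\subsection{The Hopbound}\label{sec:hopbound}

Fix distinct $u,v\in V$ and let $P=P_{uv}$. Scaling all weights does not change which edges belong to $H$. So we may assume that $\eps|P|=3(1600/\eps)^k$.

Let the {\em cost} of a walk in $G\cup H$ be its length plus its number of edges. For $s\preceq t$ on $P$, let $F(s,t)$ be the minimum cost of an $s$--$t$ walk, minus $d(s,t)$. Take $h=k+1$ and $f_i=r_i$. Property (F1) holds because $P$ is a shortest path whose edges belong to $G$. Property (F2) follows from Claim~\ref{cl:jump} with $i=0$, and (F3) is the same claim with $i\ge1$. Lemma~\ref{lem:path} gives
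\[
F(P)\le3\eps|P|=9(1600/\eps)^k~.
\]
A cheapest $u$--$v$ walk thus has length at most $(1+3\eps)|P|$. Its length is at least $|P|$, so it has at most $F(P)$ edges. Replacing $\eps$ by $\eps/3$ and using Lemma~\ref{lem:size}, we obtain our main result.

\begin{theorem}\label{thm:hopset}
For every undirected weighted graph on $n$ vertices and every integer $k\ge1$, there is a set of $O(n^{1+1/(2^{k+1}-1)})$ edges that is a $(1+\eps,\beta)$-hopset with
\[
\beta=9\,(4800/\eps)^k~,
\]
simultaneously for all $0<\eps\le1$.
\end{theorem}

For an integer $\kappa\ge2$, the choice $k=\lfloor\log\kappa\rfloor$ gives size $O(n^{1+1/\kappa})$ and $\beta=\kappa^{\log(1/\eps)+O(1)}$. For $\kappa=\lfloor\log n\rfloor$, the size is $O(n)$ and $\beta=(\log n)^{\log(1/\eps)+O(1)}$.

\section{Emulators and Spanners}\label{sec:emu}

\subsection{Emulators}

An emulator cannot use the edges of $G$, so we need a crude bound for single edges.

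\begin{claim}\label{cl:crude}
For all $x,y\in V$, $d_H(x,y)\le2\cdot7^k\,d(x,y)$.
\end{claim}
\begin{proof}
Let $\Delta_i$ be as in Claim~\ref{cl:jump}, and call $i$ {\em good} if $3\Delta_i<\max\{r_{i+1}(x),r_{i+1}(y)\}$. If $i$ is not good, then $\Delta_{i+1}\le6\Delta_i+d(x,y)\le7\Delta_i$. Since $\Delta_0=d(x,y)$ and $\Delta_{k+1}=\infty$, there is a first good index $i\le k$, and $\Delta_i\le7^i d(x,y)$. Claim~\ref{cl:jump}, possibly with $x$ and $y$ exchanged, gives $d_H(x,y)\le2\Delta_i$.
\end{proof}

Let $k\ge2$ and $P=P_{uv}$. Scale the weights so that $W=W(u,v)$ equals $1/(2\cdot7^k)$. We apply Section~\ref{sec:path} with
\[
F(s,t)=d_H(s,t)-d(s,t),\qquad h=k,\qquad f_i=r_{i+1}~.
\]
Property (F1) follows from Claim~\ref{cl:crude} and the triangle inequality, and (F3) follows from Claim~\ref{cl:jump}.

For (F2), let $J$ be $(1,R)$-clear with $R\ge32$, so that $r_2\ge R$ on $J$. By Claim~\ref{cl:jump} with $i=0$, an edge of $J$ with positive error has $r_1\le3W$ at both endpoints. If there is no such edge, then $F(J)=0$. Otherwise let $s$ and $t$ be the first and last vertices of $J$ incident to such edges. As $3(6W+R/8)<R$, Claim~\ref{cl:jump} with $i=1$ gives $F(J)\le F(s,t)\le12W\le1$.

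Lemma~\ref{lem:path} now shows that $d_H(u,v)\le(1+2\eps)d(u,v)+6\cdot7^k(1600/\eps)^{k-1}W$. Halving $\eps$ proves the following, for any choice of the sampling probabilities.

\begin{theorem}\label{thm:emu}
Let $k\ge2$. For all $0<\eps\le1$ and $u,v\in V$,
\[
d_H(u,v)\le(1+\eps)\,d(u,v)+42\,(22400/\eps)^{k-1}\,W(u,v)~.
\]
In particular, every unweighted graph has a $(1+\eps,O(1/\eps)^{k-1})$-emulator with $O(n^{1+1/(2^{k+1}-1)})$ edges.
\end{theorem}

In an unweighted graph, for a pair at distance $d$ we may take $\eps=\min\{1,22400\,d^{-1/k}\}$. The additive error is then $O(d^{1-1/k})+2^{O(k)}$. This removes a factor $k$ from the leading term in \cite{TZ06}.

\subsection{Spanners and Pairwise Spanners}

To obtain subgraphs, we replace the edges of $H$ by shortest paths. The next lemma is due to Pettie \cite{P09} and to Elkin and Shabat \cite{ES23}, and rests on a counting argument of \cite{CE06}. We include its short proof.

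\begin{lemma}\label{lem:support}
Let $\nu=n^{1/\kappa}$, $k=\lceil\log_{4/3}(\kappa+1)\rceil$ and $q_i=\nu^{-(4/3)^i/3}$. There is a subgraph $G'$ of $G$, of expected size $O(kn\nu)$, that contains a shortest path between the endpoints of every edge of $H$.
\end{lemma}
\begin{proof}
Take the pivots $p_{i+1}(u)$ to be the roots of a shortest-path forest grown from $A_{i+1}$. These forests have at most $kn$ edges in total.

For each level $i$, insert the paths $P_{uv}$ with $u\in A_i$ and $v\in B'_i(u)$ in nondecreasing order of length. If $P_{uv}$ meets an earlier path of this level, both ends of that path are within distance $2d(u,v)<\delta_i(u)$ of $u$. So $P_{uv}$ meets at most $|B_i(u)|^2$ earlier paths. Traverse $P_{uv}$ from $u$. Each new edge leads either to a vertex on no earlier path of this level, or to the first vertex of the intersection with such a path. Hence level $i$ contributes at most $n+\sum_{u\in A_i}|B_i(u)|^3$ edges.

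We have $n_i=n\nu^{1-(4/3)^i}$. By \eqref{eq:bunch}, for $i<k$ the sum has expectation at most $6n_i/q_i^3=6n\nu$. For $i=k$ the sum is $|A_k|^4$, whose expectation is $O(1)$ because $n_k\le1$.
\end{proof}

\begin{theorem}\label{thm:span}
Let $\kappa\ge4$ be an integer and let $0<\eps\le1/2$.
\begin{enumerate}
\item Every unweighted graph has a $(1+\eps,\beta)$-spanner with $O((\beta/\eps)\,n^{1+1/\kappa})$ edges, where $\beta=\kappa^{\log(1/\eps)+O(1)}$.
\item Every weighted graph has a subgraph $G'$ with $O(n^{1+1/\kappa}\log\kappa)$ edges, independent of $\eps$, such that $d_{G'}(u,v)\le(1+\eps)d(u,v)+\kappa^{O(\log(1/\eps))}W(u,v)$ for all $u,v$.
\item Every set $\cP$ of pairs in a weighted graph has a pairwise $(1+\eps)$-spanner with $O(n^{1+1/\kappa}\log\kappa)+|\cP|\cdot\kappa^{O(\log(1/\eps))}$ edges.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first item, take a $(1+\eps/2,\beta)$-emulator from Theorem~\ref{thm:emu}, and let $L=\lceil2\beta/\eps\rceil$. Replace each of its edges of weight at most $2L$ by a shortest path, and delete the others. The emulator's guarantee survives for pairs at distance at most $L$. Cut any longer shortest path into pieces of length $L$ and one shorter piece. The pieces of length $L$ have stretch at most $1+\eps$, so the additive term is paid only once.

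For the other two items, take $H$ and $G'$ from Lemma~\ref{lem:support}, where $k=O(\log\kappa)$. Since $d_{G'}\le d_H$, the second item follows from Theorem~\ref{thm:emu}. By Section~\ref{sec:hopbound}, each pair of $\cP$ has a $(1+\eps)$-approximate path with $O(1/\eps)^k$ edges in $G\cup H$. Adding to $G'$ the edges of $G$ on these paths proves the third item.
\end{proof}

\section{A Nearly Matching Lower Bound}\label{sec:lower}

\subsection{Rigid Line Systems}

Fix integers $D\ge2$, $\ell\ge2$, $h\ge1$ and $\Gamma\ge2h\ell$, to be chosen later. A {\em line system} with $R$ layers consists of a finite set $\cL$ of {\em lines} and maps $\pi_0,\dots,\pi_{R-1}$ defined on $\cL$. It determines an unweighted layered graph. Layer $t$ has one vertex for each value of $\pi_t$, and each line $\lambda$ contributes a path through $\pi_0(\lambda),\dots,\pi_{R-1}(\lambda)$. Edges contributed by different lines are regarded as distinct. The edges between layers $t$ and $t+1$ form {\em gap} $t$. A layer is {\em shared} if each of its vertices lies on at least $D$ lines, and {\em private} if each lies on exactly one.

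For a walk $Q$, let $Z(Q)$ be the set of gaps that $Q$ crosses backwards at least once. Gap $t$ is {\em safe} for $Q$ if
\[
|I\cap Z(Q)|<|I|/\Gamma\qquad\text{for every finite interval of integers $I$ containing $t$.}
\]
A safe gap is not in $Z(Q)$, so a walk from the first layer to the last crosses it exactly once. Also, a safe gap remains safe if $Z(Q)$ shrinks.

\begin{claim}\label{cl:safe}
At most $2\Gamma|Z(Q)|$ gaps are not safe for $Q$.
\end{claim}
\begin{proof}
Take a minimal cover of these gaps by intervals $I$ with $|I|\le\Gamma|I\cap Z(Q)|$. By minimality, no integer lies in three of the intervals. So their total length is at most $2\Gamma|Z(Q)|$.
\end{proof}

A line system is {\em rigid} if, for every line $\lambda$, every walk $Q$ from the first vertex of $\lambda$ to its last uses the edge of $\lambda$ in each gap that is safe for $Q$. It suffices to check this for simple paths, since deleting a closed subwalk only shrinks $Z(Q)$ and the set of edges used. A rigid system has no parallel edges, because every gap is safe for a walk that only moves forward.

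Our goal is a rigid system with many layers, all of them shared, and few lines. We use the following form of Behrend's construction \cite{B46}.

\begin{claim}\label{cl:behrend}
Let $L=\log|\cL|\ge1$. There are a finite abelian group $\mathbb{A}$ with $\log|\mathbb{A}|\le L+O(\sqrt L\log\ell)$, and a map $\phi:\cL\to\mathbb{A}$, such that $\phi(\lambda_1)+\dots+\phi(\lambda_{\ell-1})=(\ell-1)\phi(\lambda)$ implies $\lambda_1=\dots=\lambda_{\ell-1}=\lambda$.
\end{claim}
\begin{proof}
Let $b=\lceil\sqrt L\rceil$, and identify the lines with distinct vectors in $\{0,\dots,2^b-1\}^b$. Let $\mathbb{A}=(\mathbb{Z}_{\ell2^b})^b\times\mathbb{Z}_{\ell b4^b}$ and $\phi(\lambda)=(\lambda,\|\lambda\|^2)$. Sums of $\ell-1$ such vectors do not wrap around. So the equation holds over the integers, where it yields $\sum_i\|\lambda_i-\lambda\|^2=0$.
\end{proof}

The first operation, a version of the obstacle product \cite{AB17,ABP18}, makes a system longer.

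\begin{lemma}\label{lem:stretch}
Let $X$ be a rigid system with $2^L\ge2$ lines and $R$ layers, $a$ of them shared. There is a rigid system with at most $2^{2L+O(\sqrt L\log\ell)}$ lines and at most $(1+1/h)\ell R$ layers, $\ell a$ of them shared.
\end{lemma}
\begin{proof}
Take $\mathbb{A}$ and $\phi$ from Claim~\ref{cl:behrend}, and let $w=\lceil R/h\rceil$. The new lines are the pairs $(x,\lambda)\in\mathbb{A}\times\cL$. The layers form $\ell$ {\em blocks} of $R$ layers each, numbered $0,\dots,\ell-1$, with $w-1$ private layers between consecutive blocks. In layer $t$ of block $i$, the line $(x,\lambda)$ passes through the vertex
\[
\big(x+i\phi(\lambda),\ \pi_t(\lambda)\big)~.
\]
For every $y\in\mathbb{A}$ and $\lambda\in\cL$, exactly one $x$ satisfies $x+i\phi(\lambda)=y$. So each block is a disjoint union of copies of $X$, indexed by $y\in\mathbb{A}$, and it has $a$ shared layers. Between consecutive blocks, the line $(x,\lambda)$ follows its own {\em connector}, a path of $w$ edges that increases the index of the copy by $\phi(\lambda)$. The number of layers is
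\[
R'=\ell R+(\ell-1)(w-1)\le(1+1/h)\ell R\le2\ell hw\le\Gamma w~.
\]

Let $Q$ be a simple path from the first vertex of $(x,\lambda)$ to its last. Whenever it enters a connector, it traverses all of it. If it traverses one backwards, then $|Z(Q)|\ge w\ge R'/\Gamma$. The interval of all gaps then shows that no gap is safe, and there is nothing to prove.

Otherwise $Q$ visits one copy of $X$ in each block, in order. It uses $\ell-1$ connectors, belonging to some lines $(x_i,\lambda_i)$. It starts in copy $x$ and ends in copy $x+(\ell-1)\phi(\lambda)$, so Claim~\ref{cl:behrend} gives $\lambda_i=\lambda$ for all $i$. The copy visited in block $i$ is therefore $x+i\phi(\lambda)$, and hence $x_i=x$. Thus $Q$ uses every connector of $(x,\lambda)$. Inside each block it is a path between the two ends of $\lambda$ in a copy of $X$. A gap of the block that is safe for $Q$ is safe for this subpath, so the rigidity of $X$ completes the proof.
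\end{proof}

The private layers have too many vertices. The second operation eliminates them, with no change in $\Gamma$.

\begin{lemma}\label{lem:shift}
Let $X$ be a rigid system with $2^L$ lines and $R\ge2$ layers, $a\ge1$ of them shared. Let $q=\lceil(2R/a)\ln R\rceil$. There is a rigid system with $2^{qL}$ lines and $R$ layers, all of them shared.
\end{lemma}
\begin{proof}
For an integer $s$ with $|s|<R$, define a system $X^s$ with the same lines and with $R$ layers. Its layer $t$ is given by $\pi^s_t=\pi_{t+s}$ if $0\le t+s<R$, and is private otherwise. So $X^s$ consists of a window of consecutive layers of $X$, with a pendant path attached for each line.

We claim that $X^s$ is rigid. A simple path between the ends of $\lambda$ traverses the pendant path of $\lambda$ forwards, and enters no other pendant path. Extend its part inside the window along $\lambda$, to a walk between the ends of $\lambda$ in $X$. This walk has the same backward gaps, up to the shift. So the claim follows from the rigidity of $X$.

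Choose $s_1,\dots,s_q$ independently and uniformly from $\{-(R-1),\dots,R-1\}$. A given layer is shared in none of $X^{s_1},\dots,X^{s_q}$ with probability $(1-\frac{a}{2R-1})^q<1/R$. Hence we can fix shifts so that every layer is shared in at least one of these systems.

The new system has line set $\cL^q$. In layer $t$, the line $(\lambda_1,\dots,\lambda_q)$ passes through $(\pi_t^{s_1}(\lambda_1),\dots,\pi_t^{s_q}(\lambda_q))$. The number of lines through a vertex is the product of the corresponding numbers in the coordinates, so every layer is shared.

Let $Q$ be a walk between the ends of $(\lambda_1,\dots,\lambda_q)$, and let $t$ be safe for $Q$. Then $Q$ crosses gap $t$ once, along the edge of some line $(\mu_1,\dots,\mu_q)$. The projection of $Q$ to coordinate $c$ is a walk between the ends of $\lambda_c$ in $X^{s_c}$, and its set of backward gaps is exactly $Z(Q)$. By rigidity, $\mu_c=\lambda_c$. This holds for every $c$, so the new system is rigid.
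\end{proof}

Start with the system that has one layer, one vertex and $D$ lines. It is trivially rigid. Apply Lemma~\ref{lem:stretch} $j\ge1$ times. Each application changes $\sqrt L$ to at most $\sqrt{2L}+O(\log\ell)$, so at the end $L=O(2^j(\log D+\log^2\ell))$. There are $a=\ell^j$ shared layers, and $R/a\le(1+1/h)^j$. Now Lemma~\ref{lem:shift} gives a rigid system $Y$ with $R$ layers, all shared, and $N$ lines, where
\begin{equation}\label{eq:Y}
\ell^j\le R\le(2\ell)^j,\qquad \log N=O\big(j\log\ell\cdot(2+2/h)^j\cdot(\log D+\log^2\ell)\big)~.
\end{equation}

\subsection{From Line Systems to Hopsets and Emulators}

\begin{theorem}\label{thm:lower}
There are absolute constants $\eps_0,c>0$ such that for every $0<\eps\le\eps_0$ there is $\kappa_0$ with the following property. For all $n$ and $\kappa_0\le\kappa\le\log n$, there is an unweighted graph on $n$ vertices in which every $(1+\eps,\beta)$-hopset, emulator or spanner with at most $n^{1+1/\kappa}$ edges has
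\[
\beta\ge\kappa^{\log(1/\eps)-\log\log(1/\eps)-c}~.
\]
\end{theorem}
\begin{proof}
Build the system $Y$ with
\[
\Gamma=\Big\lfloor\frac1{2\eps}\Big\rfloor,\quad h=\Big\lceil\log\frac1\eps\Big\rceil,\quad \ell=\Big\lfloor\frac{\Gamma}{2h}\Big\rfloor,\quad j=\Big\lfloor\Big(1-\frac2h\Big)\log\kappa\Big\rfloor,\quad D=\big\lceil8(2\ell)^{2j}n^{1/\kappa}\big\rceil~.
\]
For small $\eps_0$ and large $\kappa_0$ we have $\ell\ge2$ and $j\ge1$. Since $\kappa\le\log n$, we have $\log D=O_\eps(j(\log n)/\kappa)$. Also $(2+2/h)^j\le2^{(1+2/h)j}\le\kappa^{1-4/h^2}$. So \eqref{eq:Y} gives
\[
\log N=O_\eps\big(\kappa^{-4/h^2}\log^2\kappa\big)\cdot\log n\le\log n
\]
for large $\kappa_0$. All layers are shared and $D\ge R$, so $Y$ has $n'\le RN/D\le n$ vertices.

Let $G$ consist of $\lfloor n/n'\rfloor$ disjoint copies of $Y$, padded with isolated vertices. Its lines are edge-disjoint, and their number is at least
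\[
\frac{nN}{2n'}\ge\frac{nD}{2R}\ge4Rn^{1+1/\kappa}~.
\]
Let $H$ be a hopset or an emulator with at most $n^{1+1/\kappa}$ edges. For each edge of $H$ of weight at most $2R$, fix a shortest path in $G$ between its endpoints. Together these paths have at most $2Rn^{1+1/\kappa}$ edges, so they use no edge of some line $\lambda$. Let $u,v$ be the ends of $\lambda$. Their distance is $r=R-1$.

A $u$--$v$ walk in $G$ with $z$ backward steps has length $r+2z$. By rigidity and Claim~\ref{cl:safe}, it uses at least $r-2\Gamma z\ge r-z/\eps$ edges of $\lambda$.

If $H$ is a hopset, take a $u$--$v$ path in $G\cup H$ with at most $\beta$ edges and length at most $(1+\eps)r$. Replace its hopset edges by the fixed paths. The resulting walk has $z\le\eps r/2$, so it uses at least $r/2$ edges of $\lambda$. None of them came from a hopset edge. Hence $\beta\ge r/2$.

If $H$ is an emulator and $d_H(u,v)\le2R$, expand a shortest $u$--$v$ path of $H$ in the same way. The resulting walk uses no edge of $\lambda$, so $z\ge\eps r$ and $d_H(u,v)\ge(1+2\eps)r$. This inequality also holds when $d_H(u,v)>2R$. Hence $\beta\ge\eps r$. Spanners are a special case of emulators.

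In all cases $\beta\ge\eps\ell^j/2$. Since $\log\ell\le h$, for large $\kappa_0$ we get
\[
\log\beta\ge(1-2/h)\log\kappa\cdot\log\ell-O_\eps(1)\ge(\log\ell-3)\log\kappa~.
\]
Finally, $\log\ell=\log(1/\eps)-\log\log(1/\eps)-O(1)$.
\end{proof}

For any constant $C\ge1$, we may take $\kappa=\log n/(C\log\log n)$. So for fixed $\eps\le\eps_0$ and large $n$, even $n\log^Cn$ edges require $\beta\ge(\log n)^{\log(1/\eps)-\log\log(1/\eps)-c-1}$. By Theorems~\ref{thm:hopset} and~\ref{thm:emu}, hopsets and emulators with $O(n)$ edges achieve $\beta=(\log n)^{\log(1/\eps)+O(1)}$.

\appendix

\section{Centralized and PRAM Constructions}\label{sec:alg}

The algorithms here follow \cite{TZ05,EN19b}. The improvement in $\beta$ comes from Sections~\ref{sec:hop} and~\ref{sec:emu}. Throughout this appendix, $0<\eps<1$ is a constant.

Let $1/\log n\le\rho\le1/2$, and set
\[
k=\lceil\log\log n\rceil+\lceil1/\rho\rceil,\qquad q_i=\max\{2^{-2^i-1},\,n^{-\rho}\}~.
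\]
The last $\lceil1/\rho\rceil$ probabilities equal $n^{-\rho}$, so $n_k\le1$. Up to and including the first index with $q_i=n^{-\rho}$, we have $n_i=n2^{1-i-2^i}$ and $n_i/q_i\le4n2^{-i}$. After that, $n_i/q_i$ drops by a factor $n^\rho\ge2$ per level. So $\mathbb{E}|H|=O(n)$ by \eqref{eq:size}. Both as a hopset and as an emulator, $H$ has $\beta=O(1/\eps)^k=2^{O(1/\rho)}\polylog\, n$.

\paragraph{Centralized model.} The pivots of a level are found by one run of Dijkstra's algorithm. For each $v\in A_i\setminus A_{i+1}$, the truncated search of \cite{TZ05} finds the cluster $\{x:d(x,v)<d(x,A_{i+1})\}$ and its distances from $v$, scanning only edges incident to the cluster. These clusters determine the half-bunches. As in \eqref{eq:bunch}, each vertex lies in at most $n^\rho$ clusters per level in expectation. The expected time is therefore $\tilde O(|E|\cdot n^\rho)$. For $\rho=1/\log\log n$, this is $|E|\cdot n^{o(1)}$ and $\beta$ is polylogarithmic. Each further run of Dijkstra's algorithm on $H$ takes $O(n\log n)$ expected time.

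\paragraph{PRAM.} Let $\rho$ be a constant. A randomized algorithm of \cite{EN19b} computes a $(1+\eps,\beta_0)$-hopset $H_0$, with $\tilde O(n^{1+\rho})$ edges and constant $\beta_0$, in polylogarithmic time and $\tilde O(|E|\cdot n^\rho)$ work. Let $\tilde d$ be the $\beta_0$-hop distance in $G\cup H_0$, so that $d\le\tilde d\le(1+\eps)d$. Sample the sets $A_i$ independently of $H_0$.

For each level $i$, run $\beta_0$ rounds of Bellman--Ford from $A_i$. After each round, every vertex keeps only its $b=\Theta(n^\rho\log n)$ nearest sources, with ties broken by identifier. This correctly lists the $b$ nearest sources under $\tilde d$. Indeed, if a source is beaten by $b$ others at some vertex, then every extension of that path is beaten by $b$ sources too. The time is polylogarithmic and the work is $\tilde O(|E|\cdot n^{2\rho})$.

With high probability, every list contains a vertex of $A_{i+1}$ or contains all of $A_i$. Let the pivot of $u\in A_i$ be the first vertex of $A_{i+1}$ in its list. Join $u$ to its pivot and to all earlier vertices of the list, or to the whole list if there is no pivot, using $\tilde d$ for the weights. The bound \eqref{eq:size} holds as before. Since $\tilde d\le2d$, the vertex $u$ is joined to its whole half-bunch with respect to this pivot. So Section~\ref{sec:hop} applies, and the approximate weights cost one more factor of $1+\eps$. After rescaling $\eps$ and $\rho$, we have the following.

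\begin{theorem}\label{thm:alg}
Let $G$ be a connected undirected weighted graph on $n$ vertices, and let $\eps>0$ be a constant.
\begin{enumerate}
\item A $(1+\eps,\polylog\, n)$-hopset of expected size $O(n)$ can be computed in expected time $|E|\cdot n^{o(1)}$.
\item For any $S\subseteq V$, in expected time $|E|\cdot n^{o(1)}+O(|S|n\log n)$ one can compute, for all $(u,v)\in S\times V$, an estimate between $d(u,v)$ and $(1+\eps)d(u,v)+W(u,v)\cdot\polylog\, n$.
\item For any constant $\rho>0$, a $(1+\eps,\polylog\, n)$-hopset of expected size $O(n)$ can be computed with high probability in polylogarithmic parallel time and $\tilde O(|E|\cdot n^\rho)$ work.
\end{enumerate}
\end{theorem}

\end{document}
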